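\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
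\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Hamilton's problem up to polynomial equivalence]{Essential dimension relative to branched covers: Hamilton's problem up to polynomial equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $j\ge1$. For a finite group $G$, let $d_j(G)$ be the least degree of an auxiliary equation that reduces the generic equation with Galois group $G$ over $\Cb$ to $j$ parameters. We prove that $d_j(G)$ is polynomially equivalent, uniformly in $G$, to the least index of an abelian subgroup of $G$ with $j$ generators. In particular, for non-abelian simple groups it grows at least like a fixed power of $|G|$. The main new tool is an inequality of Castelnuovo type in arbitrary dimension.
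\end{abstract}
\maketitle

\section{Introduction}

All varieties are over $\Cb$. Let $G$ be a finite group with a faithful representation $V$, and put $L=\Cb(V)$ and $K=L^G$. The extension $L/K$ is the generic equation with group $G$. For a field $E\supset K$, the \emph{essential dimension} of the $G$-Galois algebra $L\otimes_KE$ is the least transcendence degree over $\Cb$ of a subfield of $E$ to which it descends \cite{BR}. It counts the parameters that remain once the elements of $E$ are regarded as known.

\begin{definition}[{\bf Relative essential dimension} \cite{FW}]
Let $\ed(G;\le d)$ be the minimum of the essential dimension of $L\otimes_KE$ over all extensions with $[E:K]\le d$.
\end{definition}

Geometrically, $L\otimes_KE$ is an equivariant branched cover of $V$, which one tries to map to a faithful $G$-variety of small dimension. We allow this cover to be reducible, as in \cite{Sh}. Requiring irreducibility can only increase the invariant, so our lower bounds hold under either convention.

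\begin{example}[{\bf Resolvents and radicals}]\label{e:kummer}
Let $A\subset G$ be abelian of rank at most $j$, that is, generated by $j$ elements. By Kummer theory $L/L^A$ is generated by $j$ radicals. Taking $E=L^A$ gives $\ed(G;\le[G:A])\le j$.
\end{example}

One can sometimes do better. Klein reduced the generic $A_5$-equation to one parameter with a square root, although the cyclic subgroups of $A_5$ have index at least $12$. Farb and Wolfson trace the general question to Hamilton.

\begin{problem}[{\bf Hamilton}; see {\cite[Problem 1.4]{FW}}]\label{p:ham}
Determine $\ed(G;\le d)$. Equivalently, determine the numbers
\[
d_j(G):=\min\{d:\ed(G;\le d)\le j\}.
\]
\end{problem}

\para{Results}
We solve Problem~\ref{p:ham} up to polynomial equivalence, for all finite groups and any number of parameters. Let $a_j(G)$ be the least index of an abelian subgroup of $G$ of rank at most $j$.

\begin{theorem}[{\bf Main Theorem}]\label{t:main}
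For each $j\ge1$ there are constants $C$ and $c$ such that every finite group $G$ satisfies
\[
d_j(G)\le a_j(G)\le C\,d_j(G)^{c}.
\]
\end{theorem}

Thus no accessory irrationality improves on Example~\ref{e:kummer} by more than a fixed power.

\begin{corollary}[{\bf Sample results}]\label{c:main}
For each $j\ge1$ there are constants $C,\kappa,\gamma>0$ with the following properties.
\begin{enumerate}
\item Every non-abelian finite simple group satisfies $d_j(G)\ge\kappa|G|^{\gamma}$.
\item If $G$ is non-abelian simple, has no proper subgroup of index at most $d$, and $|G|>Cd^{2j^2}$, then $\ed(G;\le d)>j$.
\item If $j\ge2$, $p\ge5$ is prime and $1\le d\le\kappa\,p^{3/(2j^2)}$, then $\ed(\PSL_2(\F_p);\le d)>j$.
\item For every odd prime $p$ we have $\kappa\,p^\gamma\le d_j(\F_p\rtimes\F_p^\times)\le p-1$.
\end{enumerate}
\end{corollary}

\begin{remarks}\mbox{}
\begin{enumerate}
\item Solving the generic equation outright takes degree $|G|$. By item (1), for a simple group, reducing it to a bounded number of parameters is polynomially as hard as solving it.
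\item The proof gives $c=O(j^5)$, which we do not expect to be optimal. The constant $C$ is not explicit. We obtain no lower bound on resolvent degree, where the degrees of the auxiliary equations are unrestricted.
\item Section~\ref{s:collapse} uses two theorems from recent preprints: the existence of good minimal models \cite{OAI,HJL}, and the RCD property of twisted K\"ahler--Einstein metrics on klt varieties \cite{GSS,FS}. They are stated there and used nowhere else.
\end{enumerate}
\end{remarks}

\begin{remark}[{\bf Previous methods}]
Farb and Wolfson \cite{FW} bound $d_1(G)$ from below for groups with no subgroup of small index and no action on a curve of small genus. Their tool is Castelnuovo's inequality, so the method is confined to $j=1$. Shukla \cite{Sh} computes all $d_j(G)$ for abelian $G$, deduces lower bounds from abelian subgroups, and shows that $d_1(S_5)=4$. The remaining general bounds come from essential dimension at a prime \cite{KM}. Neither abelian subgroups nor Sylow subgroups give any information on $\PSL_2(\F_p)$ for $j\ge2$, or on $\F_p\rtimes\F_p^\times$ for $j\ge1$.

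The case $d_j(G)=1$ of Theorem~\ref{t:main} follows from the Jordan property for rationally connected varieties \cite{PS,Bi}, which Reichstein \cite{Re} applied to essential dimension. One can also apply that property inside a $d$-th symmetric power, but this gives no polynomial control in $d$.
\end{remark}

The proof of Theorem~\ref{t:main} is an induction on dimension. An auxiliary equation of degree $d$ gives a $d$-valued equivariant map from $V$ to a variety $Z$ of dimension at most $j$. Section~\ref{s:sylow} uses this map to control the Sylow subgroups. If $Z$ is of general type, the $d$ values must collide often along a line in $V$. Section~\ref{s:cast} turns this into a bound on a Seshadri constant, and then into an equivariant fibration whose fibres have few symmetries. If $Z$ is not of general type, the minimal model program supplies a fibration, and Section~\ref{s:collapse} controls the group acting along its fibres by collapsing them with Ricci curvature bounded below. Section~\ref{s:finish} combines these steps.

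\section{Correspondences and Sylow subgroups}\label{s:sylow}

A \emph{$G$-correspondence of degree $d$ to $Z$} is a diagram of dominant equivariant rational maps of irreducible varieties
\[
V\stackrel{\pi}{\dashleftarrow}Y\stackrel{f}{\dashrightarrow}Z,
\]
where $V$ is a representation of $G$ and $\pi$ is generically finite of degree $d$. The action on $Z$ need not be faithful; we write $G_Z$ for the image of $G$ in $\Bir(Z)$. We may replace $G$ by a subgroup, and $Z$ by any birational model or equivariant image. We write $d_{(p)}$ for the $p$-part of $d$.

\begin{lemma}\label{l:corr}
If $\ed(G;\le d')\le j$, there are a subgroup $G'$ and a $G'$-correspondence of degree $d$ to a faithful $G'$-variety of dimension at most $j$, with $[G:G']\,d\le d'$.
\end{lemma}

\begin{proof}
Let $L\otimes_KE=L_0\otimes_{E_0}E$, where $[E:K]\le d'$ and $E_0$ has transcendence degree at most $j$. Choose a field factor $LE$ of this algebra, with stabilizer $G'$. Then $[G:G'][LE:L]=[E:K]$. The image of $L_0$ in $LE$ is a $G'$-stable field which generates $LE$ over $E$, so $G'$ acts faithfully on it. Take this field for $\Cb(Z)$, and $LE$ for $\Cb(Y)$.
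\end{proof}

\begin{lemma}\label{l:fix}
Consider a $G$-correspondence of degree $d$ to a projective variety $Z$ on which $G$ acts regularly.
\begin{enumerate}
\item Every abelian $p$-subgroup of $G$ has an orbit on $Z$ of size dividing $d$.
\item If $Z$ is smooth, there is a virtual $G$-vector bundle $\xi$ on $Z$ with $\chi(Z,\xi)=d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The correspondence gives an equivariant rational map $V\dashrightarrow\Sym^dZ$. The subgroup fixes the smooth point $0\in V$, so it fixes a point of $\Sym^dZ$ by the going-down theorem \cite[Proposition A.2]{RY}. This zero-cycle is a sum of orbits of $p$-power size, and the smallest size divides $d$.

(2) Let $\overline Y$ be the closure of the image of $Y$ in $V\times Z$. Its degree $d'$ over $V$ divides $d$. Resolve $\cO_{\overline Y}^{\oplus d/d'}$ by equivariant vector bundles. The Euler characteristic of the restriction of this complex to $\{v\}\times Z$ is independent of $v$, and equals $d$ for general $v$. Take $v=0$.
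\end{proof}

The first step of the next proof is a quantitative form of an index argument of Karpenko and Merkurjev \cite{KM}. The second is in the spirit of Koll\'ar and Zhuang \cite{KZ}.

\begin{proposition}\label{p:sylow}
Suppose there is a $G$-correspondence of degree $d$ to a faithful $G$-variety $Z$ of dimension at most $j$. Let $\iota_p=a_j(P)$, where $P$ is a Sylow $p$-subgroup of $G$. Then $\prod_p\iota_p\le Cd^{16j^2+3}$, with $C$ depending only on $j$.
\end{proposition}

\begin{proof}
Put $D=d_{(p)}$ if $p>j+1$, and $D=p^{2j}d_{(p)}$ otherwise.

\emph{Step 1: $P$ has an abelian normal subgroup $N$ such that the exponent of $P/N$ divides $D$.}
Let $Q\subset P$ be central of order $p$, with faithful character $\lambda$. Let $b$ be the least dimension of an irreducible representation of $P$ nontrivial on $Q$. Since dimensions are powers of $p$, it divides the dimension of every such representation. We claim that $b\mid D$.

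Let $Z'$ be a smooth projective $P$-model of $Z/Q$. It carries a $P$-line bundle $\mathcal L$ on which $Q$ acts by $\lambda$: take the $\lambda$-eigensheaf of the normalization of $\cO_{Z'}$ in $\Cb(Z)$. Decompose the class $\xi$ on $Z'$ given by Lemma~\ref{l:fix} as $\sum_{a=0}^{p-1}\xi_a$, with $Q$ acting on $\xi_a$ by $\lambda^a$. Choose $a$ with $v_p(\chi(\xi_a))\le v_p(d)$. The polynomial $F(x)=\chi(\xi_a\otimes\mathcal L^x)$ has degree at most $j$, and $b\mid F(x)$ for all integers $x\not\equiv-a\pmod p$.

If $a\ne0$, then $b\mid F(0)$. If $a=0$ and $p>j+1$, the same holds because $F(0)$ is an integral combination of $F(1),\dots,F(j+1)$. In the remaining case, interpolate at $1,1+p,\dots,1+jp$. This expresses $F(0)$ as a sum of multiples of $b\binom{-1/p}{i}$ with $i\le j$, so $v_p(F(0))\ge v_p(b)-2j$. The claim follows.

Choose one such representation of dimension at most $D$ for each $Q$. Their sum is faithful, and each is monomial. Let $N$ be the subgroup acting diagonally. Then $P/N$ is a $p$-subgroup of a product of copies of $S_D$, so its exponent divides $D$.

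\emph{Step 2: bounding $[P:N]$.}
We may assume $D>1$. Now let $Z'$ be a smooth projective model of $Z/N$, and decompose its class $\xi$ according to the characters $\lambda$ of $N$. Grouping the characters into $P$-orbits, we find $\lambda$, with stabilizer $P_\lambda$, such that
\[
v_p\big([P:P_\lambda]\,\chi(\xi_\lambda)\big)\le v_p(d).
\]
The group $\Gamma=P_\lambda/N$ acts faithfully on $X=Z'\times Z'$. The class $\zeta=\xi_\lambda\boxtimes(\xi_\lambda^\vee\otimes K_{Z'})$ is $\Gamma$-equivariant, and $\chi(\zeta)=\pm\chi(\xi_\lambda)^2$ by Serre duality.

Each stabilizer $\Gamma_x$ is a monomial $p$-subgroup of $\GL_{2j}(\Cb)$ of exponent dividing $D$, so its order divides $s=D^{4j}$. The higher direct images of $\Zb$ under $E\Gamma\times_\Gamma X\to X/\Gamma$ have stalks $H^q(\Gamma_x,\Zb)$, which $s$ kills for $q>0$. By the Leray spectral sequence, $s^{4j}$ times any class in $H^{2\dim X}_\Gamma(X,\Zb)$ comes from $X/\Gamma$, and so has degree on $X$ divisible by $|\Gamma|$.

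By Riemann--Roch there is an integer $\tau\ge1$, depending only on $j$, such that $\tau\chi(\zeta)$ is the degree of an integral polynomial in the Chern classes of $\zeta$ and $T_X$. These classes are equivariant. Hence $|\Gamma|$ divides $s^{4j}\tau\chi(\xi_\lambda)^2$, and
\[
[P:N]\le\tau_{(p)}\,d_{(p)}^2\,D^{16j^2}.
\]

Finally, by Lemma~\ref{l:fix}, a subgroup of $N$ of index at most $d_{(p)}$ fixes a point of a smooth projective model of $Z$. It acts faithfully on the tangent space, so it has rank at most $j$. Multiplying over all $p$ gives the result.
\end{proof}

\section{Collisions on varieties of general type}\label{s:cast}

Let $n=\dim Z$. Call a correspondence \emph{reduced} if every component of $Y\times_VY$ that dominates $V$, other than the diagonal, has image of dimension greater than $n$ in $Z\times Z$.

\begin{lemma}\label{l:reduce}
Given a $G$-correspondence of degree $d$ to $Z$, there is a reduced $G$-correspondence, of degree dividing $d$, to a variety $Z'$ of the same dimension, such that $G_{Z'}$ is a quotient of $G_Z$ by a subgroup of order at most $d$.
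\end{lemma}

\begin{proof}
Call two $\Cb(V)$-embeddings of $\Cb(Y)$ into $\overline{\Cb(V)}$ equivalent if the two images of $\Cb(Z)$ have the same algebraic closure. This relation is compatible with the Galois action and with $G$. It therefore defines an equivariant intermediate cover $Y\dashrightarrow Y'\dashrightarrow V$. The degree $b$ of $Y$ over $Y'$ is $1$ exactly when the correspondence is reduced.

Let $Z'$ be the image of $Y'$ in $\Sym^bZ$. The points of the generic cycle are algebraic over one another, so $\dim Z'=n$. The kernel of $G_Z\to G_{Z'}$ acts freely on the support of a general cycle, so its order is at most $b$. The new correspondence has degree $d/b$. Repeat until $b=1$.
\end{proof}

We use the following theorem of Hacon, McKernan and Xu \cite[Theorem 1.4]{HMX}: there is an integer $m=m(n)$ such that, for any finite group acting on an $n$-fold of general type, the invariant $m$-canonical forms map the quotient birationally onto its image.

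Let $Z$ be of general type, with $n\ge1$. Choose a smooth projective model on which $n+1$ invariant sections of $mK_Z$ define a generically finite, $G$-invariant morphism $\varphi\colon Z\to\Pb^n$. Put $H=\varphi^*\cO(1)$. We may assume that $Z$ maps to its canonical model $Z_{\rm can}$ \cite{BCHM}, whose ample canonical divisor we denote by $K_{\rm can}$.

In affine coordinates on $\Pb^n$, the $n$ coordinate $(n-1)$-forms have poles of order at most $n$ at infinity. Wedging with their pullbacks gives injections
\begin{equation}\label{e:omega}
\Omega_Z\hookrightarrow\cO(K_Z+nH)^{\oplus n}\hookrightarrow\cO(\beta K_Z)^{\oplus n},\qquad\beta=1+nm.
\end{equation}

Recall that the Seshadri constant $\varepsilon(A;z)$ of an ample $\Qb$-divisor at a smooth point is the infimum of $A\cdot B/\mult_zB$ over curves $B$ through $z$. For $n=1$ the next theorem says that the genus is $O(d^2)$, as in Castelnuovo's inequality. Counting intersections with the diagonal to bound the degree of a cover is an idea used for curves by Hwang and To \cite{HT}.

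\begin{theorem}\label{t:cast}
If there is a reduced correspondence of degree $d$ to an $n$-fold $Z$ of general type, $n\ge1$, then $\varepsilon(K_{\rm can};z)\le C_nd^{2n}$ at every smooth point $z$ of $Z_{\rm can}$. Here $C_n$ depends only on $n$.
\end{theorem}

\begin{proof}
\emph{Step 1: curves with many collisions.}
Take $Y$ smooth and projective, with morphisms $\pi\colon Y\to\Pb(V\oplus\Cb)$ and $f\colon Y\to Z$. For a general line $\ell$, the curve $B=\pi^{-1}(\ell)$ is smooth, irreducible and of degree $d$ over $\ell$. Let $g$ be its genus. Put $h=f^*K_Z\cdot B$, which is positive since $K_Z$ is big.

The conormal bundle of $B$ is a sum of copies of $\pi^*\cO(-1)$. So $\Omega^n_Y|_B$ is filtered by line bundles of degrees $-nd$ and $2g-2-(n-1)d$. As $f^*K_Z|_B$ maps nontrivially to it, $h\le2g-2$. By Riemann--Hurwitz, the ramification divisor of $B\to\ell$ has degree greater than $h$.

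Let $T$ run over the normalized components of $B\times_\ell B$ other than the diagonal. Let $t(T)$ be the degree of either projection $T\to B$. Let $c(T)$ be the degree of the pullback to $T$ of the diagonal of $B\times B$. Then $\sum t(T)=d-1$. A ramification point of index $b$ contributes $b-1$ branches transverse to the diagonal, so $\sum c(T)>h$. Hence some $T$ satisfies
\begin{equation}\label{e:heavy}
c(T)>t(T)\,h/d.
\end{equation}
As $\ell$ varies, such curves are Zariski dense in some non-diagonal component of the fibre product that dominates $V$. Let $W\subset Z\times Z$ be the image of that component. It dominates both factors, and $\dim W>n$ because the correspondence is reduced.

\emph{Step 2: vanishing on the diagonal forces vanishing on $W$.}
For $k\ge1$ put $i=(3+\beta)dk$ and $R=H^0(Z,kK_Z)$. Let
\[
\Lambda\subset R\otimes R=H^0(Z\times Z,\ kK_Z\boxtimes kK_Z)
\]
be the space of sections vanishing to order at least $i$ along the diagonal $\Delta$. We claim that for $s\in\Lambda$ and $(z,z')\in W$, the section $s(z,\cdot)$ vanishes to order at least $k$ at $z'$.

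This is a closed condition. So it suffices to check it along the curves $(\psi_1,\psi_2)\colon T\to W$ that satisfy \eqref{e:heavy} and for which \eqref{e:omega} is an isomorphism at the general point of $\psi_2(T)$. Suppose the least order of vanishing along $T$ is $a<k$. The Taylor term of order $a$ in the second variable is then a nonzero section of
\[
\psi_1^*\cO(kK_Z)\otimes\psi_2^*\big(\cO(kK_Z)\otimes\Sym^a\Omega_Z\big).
\]
Its local coefficients are derivatives of order $a$ of $s$, so they lie in $I_\Delta^{i-a}$. It therefore vanishes on a divisor of degree $(i-a)c(T)$. By \eqref{e:omega} it gives a nonzero section, with at least these zeros, of a line bundle of degree $(2k+a\beta)t(T)h$. With \eqref{e:heavy} this yields $i-k<(2+\beta)dk$, contrary to the choice of $i$.

\emph{Step 3: $\Lambda$ is large.}
Filtering by powers of $I_\Delta$ and using \eqref{e:omega}, we get
\[
\codim\Lambda\le\sum_{a<i}h^0\big(\Sym^a\Omega_Z\otimes\cO(2kK_Z)\big)\le i^n\max_{l\le2k+i\beta}h^0(lK_Z).
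\]
Since $h^0(lK_Z)$ is asymptotic to a positive multiple of $l^n$, for large $k$ the right side is at most $C'd^{2n}k^n\dim R$, with $C'$ depending only on $n$.

Let $\Lambda_z=\{s(z,\cdot):s\in\Lambda\}\subset R$. Choose a subspace $U\subset R$ complementary to $\Lambda_z$ for general $z$. Then $\Lambda\cap(R\otimes U)=0$, so $\dim U\cdot\dim R\le\codim\Lambda$. Thus for very general $z$ and all large $k$,
\begin{equation}\label{e:corank}
\dim R/\Lambda_z\le C'd^{2n}k^n.
\end{equation}

\emph{Step 4.}
Let $M$ be the least integer greater than $n!\,C'd^{2n}$. Suppose that the Seshadri constant exceeds $M$ at some smooth point. By openness of ampleness it does so on a dense open set, which we may take to be common to $Z$ and $Z_{\rm can}$. For very general $z$, the fibre of $W$ over $z$ meets this set in infinitely many points. Choose $M$ of them and blow them up on $Z_{\rm can}$, with exceptional divisors $E_1,\dots,E_M$.

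Each $K_{\rm can}-(M+\delta)E_a$ is nef for small $\delta>0$. Averaging shows that $K_{\rm can}-(1+\delta/M)\sum E_a$ is nef, so $K_{\rm can}-\sum E_a$ is ample. By Serre vanishing, for large divisible $k$ the space $R$ surjects onto the $(k-1)$-jets at the $M$ points. These form a space of dimension at least $Mk^n/n!$, and $\Lambda_z$ maps to zero in it by Step 2. This contradicts \eqref{e:corank}.
\end{proof}

The next lemma is an equivariant version of the Seshadri-exceptional fibration of Hwang and Keum \cite{HK}. It rests on the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

\begin{lemma}\label{l:fib}
Let $G$ act on a normal projective variety $X$ of positive dimension, preserving the class of an ample $\Qb$-divisor $A$. Suppose $\varepsilon(A;z)<M$ at every smooth point. Then there is an equivariant dominant map $X\dashrightarrow X_1$ whose general fibre has irreducible closure $F$ of dimension $r\ge1$, with $A^r\cdot F\le(rM)^r$.
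\end{lemma}

\begin{proof}
There is an irreducible family of pointed integral curves $(B_b,z_b)$ such that the points $z_b$ are dense in $X$ and $A\cdot B_b<M\mult_{z_b}B_b$. We consider this family together with its $G$-translates. For $R\subset X\times X$, write $R(u)$ for the fibre over $u$ under the first projection.

Let $R_0$ be the diagonal. Given $R_i$, choose one of the families and a component of $\{(u,b):(u,z_b)\in R_i\}$ dominating $R_i$. Let $R_{i+1}$ be the closure of the union of the corresponding curves $\{u\}\times B_b$. It is irreducible and contains $R_i$. Continue as long as some choice increases the dimension. We end with $R=R_l$ of dimension $\dim X+r$, where $1\le l\le r$. By maximality, for $(u,z)$ in a dense open set $R^\circ\subset R$, every curve $B_b$ with $z_b=z$ lies in $R(u)$.

For general $z$, every component of $R_i(z)$ contains $z$, since monodromy permutes the components transitively. We claim that $R_i(z)\subset R(u)$ for general $(u,z)\in R$. Suppose this holds for $i$, and let $z'$ be a general point of a component of $R_i(z)$. Then $(u,z')\in R^\circ$, because it specializes to $(u,z)$. So the curves marked at $z'$ lie in $R(u)$, which gives the claim for $i+1$.

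Thus $R(z)\subset R(u)$. Both have pure dimension $r$, and $z$ lies on only one component of $R(u)$. Hence the general fibre of $R$ is irreducible and $R(z)=R(u)$. These varieties are therefore the general fibres of a rational map $X\dashrightarrow X_1$. The field $\Cb(X_1)$ consists of the functions constant on the general curves of all the families, so it is $G$-stable.

Restricting to a general fibre $F$ and taking components, we obtain a chain $R_0\subset\dots\subset R_l=F\times F$ of the same kind. Suppose $A^r\cdot F>(rM)^r$. Counting sections over $\Cb(F)$, we find for large divisible $k$ a smooth affine open set $U\subset F$ and a nonzero section $s$ of $\mathrm{pr}_2^*(kA)$ on $U\times F$ with multiplicity greater than $rMk$ along the diagonal. Let $\mu_i$ be its multiplicity along $R_i$.

Derivatives of $s$ in the $U$-direction are sections of the same bundle. Since $R_{i+1}$ dominates the second factor, some such derivative $s'$ of order at most $\mu_{i+1}$ does not vanish on $R_{i+1}$ \cite[Proposition 2.3 and its proof]{EKL}. It has multiplicity at least $\mu_i-\mu_{i+1}$ along $R_i$. Restricting $s'$ to a general curve $\{u\}\times B_b$ gives $\mu_i-\mu_{i+1}\le Mk$. As $\mu_l=0$, we get $\mu_0\le rMk$, a contradiction.
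\end{proof}

\begin{corollary}\label{c:gt}
Given a reduced $G$-correspondence of degree $d$ to an $n$-fold $Z$ of general type, $n\ge1$, there is an equivariant dominant map $Z\dashrightarrow Z_1$ with $\dim Z_1<n$ such that the kernel $N$ of $G_Z\to G_{Z_1}$ has order at most $Cd^{2n^2}$. Here $C$ depends only on $n$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{l:fib} to $K_{\rm can}$ with $M=C_nd^{2n}+1$, and let $F\subset Z$ be the strict transform of a general fibre. The group $N$ acts faithfully on $F$, and $\varphi|_F$ is generically finite and $N$-invariant. On $Z$, the divisors $H$ and $K_{\rm can}$ are nef and $mK_{\rm can}-H$ is $\Qb$-linearly equivalent to an effective divisor. Therefore
\[
|N|\le H^r\cdot F\le m^rK_{\rm can}^r\cdot F\le(mrM)^r.\qedhere
\]
\end{proof}

\section{Actions on collapsing fibrations}\label{s:collapse}

A \emph{section} of a group is a quotient of a subgroup. The aim of this section is the following statement, which does not involve correspondences.

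\begin{proposition}\label{p:tame}
For each $n\ge1$ there is an integer $e\ge1$ with the following property. Let a finite group $\Gamma$ act faithfully on an $n$-fold that is not of general type. Then there are a projective $\Gamma$-model $Z$ and an equivariant surjection $Z\to Z_1$ with $\dim Z_1<n$, such that the kernel $N$ of the action on $Z_1$ satisfies:
\begin{enumerate}
\item every non-abelian simple section of $N$ has order at most $e$;
\item if $g\in\Gamma$ has order prime to $p$, fixes a point of $Z$ and normalizes a $p$-subgroup $A\subset N$, then $g^e$ centralizes $A$.
\end{enumerate}
\end{proposition}

We use three known results.

\smallskip
\noindent{\bf (A)} Let $(X,\Delta)$ be a projective klt pair. If $K_X+\Delta$ is pseudo-effective, the pair has a good minimal model \cite{OAI,HJL}. Otherwise it has a birational contraction to a Mori fibre space \cite{BCHM}.

\smallskip
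\noindent{\bf (B)} Let $Z$ be a projective klt $n$-fold and $\alpha$ a smooth K\"ahler form such that $c_1(K_Z)+[\alpha]$ is ample. Let $\omega$ be the current with bounded potentials in this class that solves $\Ric\omega=-\omega+\alpha$ \cite{EGZ}. Then the metric completion of $(Z_{\rm reg},\omega)$, with the measure $\omega^n$, is a compact $\mathrm{RCD}(-1,2n)$ space, and the identity of $Z_{\rm reg}$ extends to a homeomorphism with $Z$. See \cite[Theorem 1.1]{GSS} and \cite[Lemma 3.1]{FS}.

Of the RCD condition we need only the Bishop--Gromov inequality \cite{St}: concentric balls of radii $r<r'$ have volume ratio at most $v(r')/v(r)$, where $v(r)=\int_0^r\sinh^{2n-1}(s/\sqrt{2n-1})\,ds$. For related applications of such metrics to fundamental groups see \cite{FGSW,FS}.

\smallskip
\noindent{\bf (C)} A finite group that acts faithfully on a klt $n$-fold and fixes a point has an abelian normal subgroup of index bounded in terms of $n$. This is \cite[Theorem 2]{BFMS}, applied to the quotient germ with its branch divisor.

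\begin{lemma}\label{l:collapse}
In the situation of Proposition~\ref{p:tame}, one can choose $Z\to Z_1$ with $Z$ klt, and a $\Gamma$-invariant metric as in {\rm(B)}, such that $\dist(y,ay)\le1$ for all $y\in Z$ and $a\in N$.
\end{lemma}

\begin{proof}
The quotient of a smooth projective model by $\Gamma$, with its branch divisor, is a klt pair not of log general type. By (A) it has a birational contraction to a klt pair $(X,\Delta)$ with a fibration $X\to S$, $\dim S<n$, such that $K_X+\Delta$ is either pulled back from $S$ or relatively anti-ample.

Let $Z$ be the normalization of $X$ in the original function field. No divisors were extracted, so $K_Z$ is the pullback of $K_X+\Delta$, and $Z$ is klt. Let $Z\to Z_1\to S$ be the Stein factorization, and put $r=n-\dim S$.

Let $\sigma$ be the pullback to $Z$ of a sufficiently large multiple of a Fubini--Study form on $S$. Then $[\sigma]-c_1(K_Z)$ is semiample and contains an invariant smooth form $\eta\ge0$. Let $\theta$ be an invariant K\"ahler form in an ample class. Let $\mu$ be the probability measure defined by a smooth metric on $K_Z$ of curvature $\sigma-\eta$. As $Z$ is klt, $\mu$ has density in $L^{1+\delta}$ on a resolution $\widetilde Z$, for some $\delta>0$.

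For rational $0<t\le1$, take the unique bounded solution \cite{EGZ} of
\[
\omega_t=\sigma+t\theta+dd^c\phi_t,\qquad\mu_t:=\omega_t^n\Big/\!\int_Z\omega_t^n=\exp(\phi_t)\,\mu.
\]
It is invariant, and $\Ric\omega_t=-\omega_t+\eta+t\theta$, so (B) applies. Write $\dist_t$ for the distance. The constants below may depend on $Z$ but not on $t$.

\emph{The measures are uniformly dominated.}
By Jensen's inequality $\int\phi_t\,d\mu\le0$. The functions $\phi_t-\sup\phi_t$ are $(\sigma+\theta)$-plurisubharmonic, so they are bounded in $L^q(\widetilde Z)$ for every finite $q$, and hence in $L^1(\mu)$. Thus $\sup\phi_t$ is bounded above, and $\mu_t\le C\mu$.

\emph{The diameters are bounded.}
This uses a simple case of the Moser--Trudinger inequality of \cite{DMV}. Let $y_0,y_1$ realize the diameter $D_t$, and put $\rho=\dist_t(y_0,\cdot)$. Cover $\widetilde Z$ by finitely many polydiscs with algebraic coordinates. Almost every coordinate disc lies on an algebraic curve of bounded degree, so it has bounded $\omega_t$-area. As $\rho$ is $1$-Lipschitz, its Dirichlet energy on these discs is bounded.

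Apply Trudinger's inequality on the discs, change one coordinate at a time, and chain the polydiscs. With H\"older's inequality this gives, for some $\lambda>0$,
\[
\iint\exp\big(\lambda|\rho(y)-\rho(y')|^2\big)\le C
\]
with respect to a smooth volume form on $\widetilde Z\times\widetilde Z$. After decreasing $\lambda$, the same holds for $\mu\times\mu$, and so for $\mu_t\times\mu_t$. By Bishop--Gromov, the unit balls about $y_0$ and $y_1$ have $\mu_t$-measure at least $C^{-1}\exp(-CD_t)$. For $D_t>2$ we conclude that $\lambda(D_t-2)^2\le C'(1+D_t)$. So $D_t$ is bounded.

\emph{The orbits of $N$ shrink.}
Since $\sigma^{n-r+1}=0$,
\[
\int_Z\omega_t\wedge\theta^{r-1}\wedge\sigma^{n-r}=t\int_Z\theta^r\wedge\sigma^{n-r}=O(t).
\]
Let $Z^\circ$ be an invariant dense Zariski open set on which $Z$, $S$ and $Z\to S$ are smooth, and whose fibres over $Z_1$ are connected. On compact subsets of $Z^\circ$, the trace of $\omega_t$ along the fibres has integral $O(t)$. Integrate lengths of straight segments in the fibres of product charts, and chain finitely many charts along a fibre. For $a\in N$, this shows that $y\mapsto\dist_t(y,ay)$ tends to $0$ in $L^2_{\rm loc}(Z^\circ)$. Since $\mu_t\le C\mu$,
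\[
\mu_t\{y:\dist_t(y,ay)>1/2\}\longrightarrow0\qquad(t\to0).
\]
If $\dist_t(y,ay)>1$ at some point, this set contains a ball of radius $1/4$. Such balls have measure bounded below, by the diameter bound and Bishop--Gromov. So any small enough $t$ works.
\end{proof}

The next lemma is an instance of Gowers's argument on quasirandom groups \cite{Go}.

\begin{lemma}\label{l:rep}
Let a finite group $H$ act by measure-preserving isometries on a space as in {\rm(B)}. Suppose $H=AQ$, where $A$ is normal and $Q$ fixes a point $x$. Suppose also that $r=\max_{a\in A}\dist(x,ax)$ lies in $(0,1]$. Then $H$ has a representation that is nontrivial on $A$ and whose dimension is bounded in terms of $n$.
\end{lemma}

\begin{proof}
The orbit $Hx=Ax$ lies within distance $r$ of $x$. By Bishop--Gromov, an $r/4$-separated subset of it has at most $M=M(n)$ points. Hence $M$ translates of the symmetric set $S=\{h\in H:\dist(x,hx)<r/4\}$ cover $H$. Choose $a\in A$ with $\dist(x,ax)=r$, so that $a\notin S^4$.

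Consider the self-adjoint operator $T=|S|^{-1}\sum_{s\in S}s$ on the regular representation. It satisfies
\[
\tr T^2=|H|/|S|\le M,\qquad\tr T^4\ge1,\qquad\tr(aT^4)=0.
\]
Let $U$ be the sum of the isotypic components on which $A$ acts nontrivially, and let $b$ be the least dimension of an irreducible constituent of $U$. Each eigenvalue $\lambda$ of $T|_U$ has multiplicity at least $b$, so $\lambda^2\le M/b$. Therefore
\[
1\le\tr\big((1-a)T^4\big)\le2\tr(T^4|_U)\le2M^2/b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tame}]
Use the model and metric of Lemma~\ref{l:collapse}. By Jordan's theorem there is $J=J(n)$ such that the groups in (C), and the images of the representations in Lemma~\ref{l:rep}, have abelian normal subgroups of index at most $J$. Put $e=J!$.

(1) Let $T$ be a non-abelian simple section of $N$, and let $A\subset N$ be minimal among subgroups mapping onto $T$. Every proper normal subgroup of $A$ maps trivially to $T$. Apply Lemma~\ref{l:rep} with $Q=1$, at a point not fixed by $A$. The image of the resulting representation maps onto $T$, so $|T|\le J$.

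(2) Let $g$ fix $x$, and suppose $A'=[A,g^e]$ is nontrivial. The group $A'$ is normalized by $g$, and $[A',g^e]=A'$ by coprimality. Put $H=A'\langle g\rangle$. There is a quotient $\overline H$ in which $A'$ has nontrivial image $\overline{A'}$, and which has an abelian normal subgroup $U$ of index at most $J$. Indeed, use (C) if $A'$ fixes $x$, and Lemma~\ref{l:rep} otherwise. Now $\bar g^e\in U$, so $\overline{A'}=[\overline{A'},\bar g^e]\subset U$. But then this commutator group is trivial, a contradiction.
\end{proof}

\section{Finishing the proofs of Theorem~\ref{t:main} and Corollary~\ref{c:main}}\label{s:finish}

Fix $j$, and a $G$-correspondence of degree $d$ to a faithful $G$-variety of dimension at most $j$. Call a number \emph{small} if it is at most $Cd^c$ for constants depending only on $j$. These constants will be enlarged a number of times that depends only on $j$. Call a section $\Gamma$ of $G$ \emph{good} if $a_j(\Gamma)$ is small.

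By Proposition~\ref{p:sylow}, $\iota=\prod_p\iota_p$ is small. A Sylow $p$-subgroup of any section of $G$ has an abelian subgroup of rank at most $j$ and index dividing $\iota_p$. Consequently:
\begin{enumerate}
\item[(S1)] every nilpotent section of $G$ is good;
\item[(S2)] a section of exponent dividing $b$ has order at most $\iota b^j$;
\item[(S3)] if $\F_p^k$ is a section, then $p^k$ divides $p^j\iota_p$.
\end{enumerate}

\begin{lemma}\label{l:ext}
Let $\Gamma$ be a section of $G$ with a normal subgroup $N$ of small order. If $\Gamma/N$ is good, then so is $\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma/N$ is abelian of rank at most $j$. An automorphism of $N$ has order at most $|N|$ \cite{Ho}. So $\Gamma/NC_\Gamma(N)$ has order at most $|N|^j$, and $C_\Gamma(N)$ has index at most $|N|^{j+1}$. The commutator subgroup of $C_\Gamma(N)$ lies in $N$, so it is central in $C_\Gamma(N)$. Now apply (S1).
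\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The first inequality is Example~\ref{e:kummer}. For the second, Lemma~\ref{l:corr} reduces us to showing that $G$ is good in the setting above. We prove the following statement by induction on $n\le j$.

\smallskip
\emph{If $H\subset G$ has a correspondence of degree dividing $d$ to an $n$-fold $Z$, then $\Gamma=H_Z$ is good.}
\smallskip

This is trivial for $n=0$. Let $n\ge1$. By Lemmas~\ref{l:reduce} and~\ref{l:ext}, we may assume that the correspondence is reduced. If $Z$ is of general type, we conclude by Corollary~\ref{c:gt}, the inductive hypothesis for $Z_1$, and Lemma~\ref{l:ext}.

Otherwise take $Z\to Z_1$, $N$ and $e$ from Proposition~\ref{p:tame}. By induction, after passing to a subgroup of small index, we may assume that $\Gamma/N$ is abelian. Put
\[
k_0=j+\lfloor\log_2\iota\rfloor,\qquad b=d\cdot e!\cdot\iota^{j+1}\cdot\lcm(1,\dots,k_0).
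\]
The last factor is at most $4^{k_0}$, so $b$ is small.

We claim that $b$-th powers act trivially on every factor $U/U'$ of a chief series of $\Gamma$ through $N$. The factors above $N$ are central, so assume $U\subset N$.

Suppose first that $U/U'\cong T^k$ with $T$ non-abelian simple. Then $|T|\le e$ by Proposition~\ref{p:tame}(1), and $k\le k_0$ by (S3). So the exponent of $\Aut(T^k)=\Aut(T)\wr S_k$ divides $b$.

Suppose next that $U/U'\cong\F_p^k$. It suffices to consider an element $\bar g$ of $\Gamma/C_\Gamma(U/U')$ whose order is a power of a prime $q$.
\begin{itemize}
\item Let $q\ne p$. A Sylow $p$-subgroup $A$ of $U$ maps onto $U/U'$. The Frattini argument gives $\Gamma=UN_\Gamma(A)$, so $\bar g$ lifts to a $q$-element $g$ normalizing $A$. By Lemma~\ref{l:fix}(1), $g^d$ fixes a point of $Z$. By Proposition~\ref{p:tame}(2), $g^{de}$ centralizes $A$. Hence $\bar g^b=1$.
\item Let $q=p$ and $\iota_p=1$. The Sylow $p$-subgroups of $\Gamma/U'$ are abelian and contain $U/U'$, so $\bar g=1$.
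\item Let $q=p$ and $\iota_p>1$. The order of $\bar g\in\GL_k(\F_p)$ divides $p^k$, which divides $\iota_p^{j+1}$ by (S3).
\end{itemize}
This proves the claim.

The intersection of the centralizers of the chief factors is the Fitting subgroup of $\Gamma$, which is nilpotent. Its index is small by the claim and (S2). So $\Gamma$ is good by (S1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
By the Chermak--Delgado theorem \cite[Theorem 1.41]{Is}, a finite group with an abelian subgroup of index $a$ has an abelian normal subgroup of index at most $a^2$. So $a_j(G)\ge|G|^{1/2}$ for non-abelian simple $G$, and (1) follows from Theorem~\ref{t:main}. So does (4), since $a_j(\F_p\rtimes\F_p^\times)=p-1$.

For (2), suppose $\ed(G;\le d)\le j$. In Lemma~\ref{l:corr} we must have $G'=G$. Among the $G$-correspondences of degree at most $d$ to faithful $G$-varieties $Z$, choose one with $n=\dim Z$ minimal. Then $1\le n\le j$. As $G$ is simple and $|G|>d$, Lemma~\ref{l:reduce} lets us take it to be reduced.

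Corollary~\ref{c:gt} or Proposition~\ref{p:tame} now gives a map $Z\dashrightarrow Z_1$ to a variety of lower dimension. By minimality and simplicity, $G$ acts trivially on $Z_1$, so $N=G$. Hence $|G|\le Cd^{2n^2}$ in the first case, and $|G|\le e$ in the second. This proves (2).

Finally, for $p\ge5$ the group $\PSL_2(\F_p)$ is simple, has order greater than $p^3/3$, and has no proper subgroup of index less than $p$. So (3) follows from (2) when $\kappa$ is small enough.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Bi]{Bi} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BFMS]{BFMS} L. Braun, S. Filipazzi, J. Moraga and R. Svaldi, \emph{The Jordan property for local fundamental groups}, Geom. Topol. 26 (2022).

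\bibitem[BR]{BR} J. Buhler and Z. Reichstein, \emph{On the essential dimension of a finite group}, Compositio Math. 106 (1997).

\bibitem[DMV]{DMV} T.-C. Dinh, G. Marinescu and D.-V. Vu, \emph{Moser--Trudinger inequalities and complex Monge--Amp\`ere equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[FW]{FW} B. Farb and J. Wolfson, \emph{Essential dimension relative to branched covers of degree at most $n$}, arXiv:2510.22786.

\bibitem[FGSW]{FGSW} X. Fu, B. Guo, J. Song and J. Wang, \emph{Fundamental groups of Calabi--Yau spaces}, arXiv:2610.09269.

\bibitem[FS]{FS} X. Fu and J. Song, \emph{Twisted K\"ahler--Einstein metrics and orbifold fundamental groups for log canonical pair}, arXiv:2612.04996.

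\bibitem[Go]{Go} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).

\bibitem[GSS]{GSS} B. Guo, J. Song and J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem[Ho]{Ho} M. V. Horo\v sevski\u\i, \emph{On automorphisms of finite groups}, Math. USSR-Sb. 22 (1974).

\bibitem[HJL]{HJL} Z. Hu, Y. Ji and K. Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[HT]{HT} J.-M. Hwang and W.-K. To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. 134 (2012).

\bibitem[Is]{Is} I. M. Isaacs, \emph{Finite group theory}, Grad. Stud. Math. 92, Amer. Math. Soc., 2008.

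\bibitem[KM]{KM} N. Karpenko and A. Merkurjev, \emph{Essential dimension of finite $p$-groups}, Invent. Math. 172 (2008).

\bibitem[KZ]{KZ} J. Koll\'ar and Z. Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.

\bibitem[OAI]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026.

\bibitem[PS]{PS} Yu. Prokhorov and C. Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).

\bibitem[Re]{Re} Z. Reichstein, \emph{The Jordan property of Cremona groups and essential dimension}, Arch. Math. 111 (2018).

\bibitem[RY]{RY} Z. Reichstein and B. Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, with an appendix by J. Koll\'ar and E. Szab\'o, Canad. J. Math. 52 (2000).

\bibitem[Sh]{Sh} A. Shukla, \emph{The finite-degree profile of essential dimension I: general theory and characteristic prime to $|G|$}, arXiv:2610.07508.

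\bibitem[St]{St} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006).

\end{thebibliography}

\end{document}
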